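\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Huygens' principle and the field of a moving charge}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The real wave equations on Minkowski space that are known to obey Huygens'
principle are all equivalent to self-adjoint equations with rational
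coefficients. We show that neither property is necessary in any even dimension
$d\geq 6$. Darboux transformations along the light cones of an arbitrary curve
produce operators whose first order part is the Li\'enard--Wiechert potential
of the curve, and whose fundamental solution is a finite sum of distributions
carried by the light cone.

Conversely, we prove that if the field of a real analytic Huygens operator is
not algebraic, then it differs by an algebraic form from the field of one such
curve, with an integer charge of absolute value at most $(d-4)/2$.
\end{abstract}

\maketitle

\section{Huygens' principle on Minkowski space}

Sharp signals are an exceptional feature of wave propagation, and Hadamard
\cite{H} asked for all the equations that have them. We refer to
\cite{BSW,BV,G} for the history of this problem. Our concern is with
equations having a constant principal part.

Let $x^2=(x,x)$ be the form of signature $(-,+,\dots,+)$ on $\R^d$, where
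$d=2p+2$, and let $\Box$ be its Laplacian. An operator
\begin{equation}\label{1.1}
L=\Box+2(A,\nabla)+V
\end{equation}
with real coefficients is a {\em Huygens operator} if its retarded fundamental
solution is locally supported on the light cone. This property survives a change
of variables and multiplication of $L$ on either side by nonvanishing
functions. Operators related in this way are called equivalent. We identify
vectors with one-forms and call $F=dA$ the {\em field} of $L$. It is an
invariant of equivalence, and it vanishes exactly when $L$ is locally
equivalent to a self-adjoint operator, see \cite{G}.

For $d=4$, Mathisson \cite{M} and \'Asgeirsson \cite{A} proved that every
Huygens operator \eqref{1.1} is equivalent to $\Box$. Stellmacher \cite{S}
showed that this fails for $d=6$. Larger families came from Darboux
transformations in one variable \cite{LS}, from Coxeter groups \cite{BV}, from
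solitons \cite{BL} and from locus configurations \cite{CFV}. All of them have
the form $\Box+V$ with $V$ {\em rational}. On curved spaces one has in addition
G\"unther's plane waves \cite{G} and the non-self-adjoint equations of Czapor
and McLenaghan \cite{CM}.

Two questions about \eqref{1.1} with $d\geq6$ have, as far as we know, remained
open. Does Huygens' principle force $F=0$, as it does for $d=4$? Does it at
least force the equation to be algebraic, so that no arbitrary functions can
enter? We answer both in the negative, and we determine how arbitrary functions
can enter the field. We do not classify the algebraic fields, nor the potentials
$V$ compatible with a given field, so this is not a full solution of Hadamard's
problem for \eqref{1.1}.

Our method comes from the study of the heat equation on the integers by
Gr\"unbaum and Iliev \cite{GI}. They apply Darboux transformations to the free
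operator and write the fundamental solution as a pairing of a wave function with
its adjoint. These functions are rational in the spectral variable, and the
resulting expansion reduces to a finite sum. We use this idea in both
directions, with the direction of a light ray as the spectral variable. Darboux
transformations yield new finite fundamental solutions. In return, finiteness
forces the logarithmic derivative of the leading term of the wave function to be
rational, and its poles can be found. For the heat equation on the line such a
converse is due to Iliev \cite{I2}.

Here is the first new case. Take five space variables, put $r=|{\bf x}|$, and
consider
\begin{equation}\label{1.2}
\psi_{tt}-\Delta\psi+\frac2r\,\psi_t=0.
\end{equation}
If $\phi$ solves the free wave equation, then $\psi=r(\phi_t+\phi_r)+2\phi$
solves \eqref{1.2}. With $r'=|{\bf y}|$ and $\Gamma=|{\bf x}-{\bf y}|^2-t^2$,
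the fundamental solution is, for small $t>0$, a constant multiple of
\begin{equation}\label{1.3}
\frac{r+r'-t}{r+r'+t}\,\delta'(\Gamma)-\frac{1}{(r+r'+t)^2}\,\delta(\Gamma).
\end{equation}
The coefficient $1/r$ is the potential of a charge at rest. (On an interval, the
damping $2/x$ is known to extinguish solutions in finite time \cite{CC}.) We
shall see that Huygens' principle persists when the charge moves
{\em in an arbitrary way}.

The operators are constructed in section 2, and their fundamental solutions are
computed in section 3, see Theorem~\ref{th3.1}. In section 4 we attach a
rational one-form on the sphere of light rays to an arbitrary analytic Huygens
operator. Forms of this kind are classified in section 5. Section 6 contains the
converse, Theorem~\ref{th6.1}, and an example.

\section{Darboux transformations along a family of light cones}

Let $\gamma(\tau)$ be a smooth curve in $\R^d$. Consider a domain on which
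the equation $(x-\gamma(\tau))^2=0$ has a smooth solution $\tau(x)$, and assume
that
\begin{equation*}
\ell=x-\gamma(\tau(x))\quad\text{satisfies}\quad\rho=(\ell,\gamma')\neq0.
\end{equation*}
For a timelike curve one can take the retarded time, away from the curve.
Differentiating $\ell^2=0$ we find
\begin{equation}\label{2.1}
\nabla\tau=\frac{\ell}{\rho},\qquad \Box\tau=\frac{2p}{\rho},\qquad
\nabla\rho=\gamma'+\big((\ell,\gamma'')-\gamma'^2\big)\nabla\tau.
\end{equation}
Introduce the vector fields $N=(\ell,\nabla)$ and $T=\rho^{-1}(\gamma',\nabla)$,
and for real $c$ put
\begin{equation}\label{2.2}
L_c=\Box+2cT.
\end{equation}
Thus $A=c\gamma'/\rho$ is given by the Li\'enard--Wiechert formula for a charge
$c$. We have $N\tau=0$, $N\rho=\rho$ and $T\ell=0$, whence
\begin{equation*}
TN=(N+1)T,\qquad \Box N=(N+2)\Box-2(N+p+1)T.
\end{equation*}
These relations give the Darboux transformation
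\begin{equation}\label{2.3}
L_{c+1}\,(N+p+c)=(N+p+c+2)\,L_c.
\end{equation}
For a positive integer $c$, the operator $L_c$ is therefore reached from
$L_0=\Box$ in $c$ steps. The field $T$ is divergence free, so the adjoint of
$L_c$ is $L_{-c}$.

The field of $L_c$ is $cF_\gamma$, where by \eqref{2.1}
\begin{equation}\label{2.4}
F_\gamma=d\tau\wedge\Big(\frac{\gamma''}{\rho}
-\frac{(\ell,\gamma'')-\gamma'^2}{\rho^2}\,\gamma'\Big),\qquad
F_\gamma(\ell,\cdot)=-\frac{\gamma'^2}{\rho^2}\,\ell.
\end{equation}
It follows that the curve cannot be transformed away.

\begin{Proposition}\label{pr2.1}
Consider the operators \eqref{2.2} with $\gamma$ timelike and $c>0$.
\begin{enumerate}
\item[(i)] They are nowhere equivalent to self-adjoint operators.
\item[(ii)] A local equivalence between two of them is induced by a conformal
map that takes an arc of one curve onto an arc of the other.
\item[(iii)] If no arc of $\gamma$ is analytic, or lies on a hyperplane or on a
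quadric $(x-x_0)^2={\rm const}$, then $L_c$ has no continuous symmetry.
\end{enumerate}
\end{Proposition}

\begin{proof}
By \eqref{2.4} the form $cF_\gamma$ has rank two, which gives (i). Moreover,
$\ell$ spans the only eigendirection of $X\mapsto cF_\gamma(X,\cdot)$ with a
positive eigenvalue. An equivalence is a conformal map preserving the field. It
thus preserves the direction of $\ell$, the cones $\tau={\rm const}$, and their
vertices. This is (ii).

By (ii), a continuous symmetry is generated by a conformal vector field tangent
to $\gamma$. Its orbits are analytic, so in case (iii) it vanishes along an arc
of $\gamma$. The vectors $(1,x,-x^2/2)$, with $x$ on this arc, then lie in one
eigenspace of a nonzero element of ${\mathfrak{so}}(2,d)$. They satisfy a linear
relation, contrary to the assumption.
\end{proof}

\section{The fundamental solution}

For $x$ close to $y$ write $\tau_x=\tau(x)$, $\tau_y=\tau(y)$ and
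\begin{equation*}
\Gamma=(x-y)^2,\quad a=(y-\gamma(\tau_x))^2,\quad b=(x-\gamma(\tau_y))^2,\quad
e=(\gamma(\tau_x)-\gamma(\tau_y))^2.
\end{equation*}
The quotients $a/(\tau_x-\tau_y)$ and $b/(\tau_y-\tau_x)$ are smooth and equal
$-2\rho$ on the diagonal, while $e$ is divisible by $(\tau_x-\tau_y)^2$. Hence
\begin{equation*}
h=-\frac ab\qquad\text{and}\qquad\kappa=\frac{e}{ab}
\end{equation*}
are smooth, and $h(y,y)=1$.

For $k\geq p$ let $f_k(\Gamma)$ be $\Gamma^{k-p}/(k-p)!$ when $\Gamma<0$, and
zero otherwise. Define the remaining $f_k$ by $f_{k-1}=f_k'$. Then
\begin{equation}\label{3.1}
f_k'=f_{k-1},\qquad \Gamma f_{k-1}=(k-p)f_k.
\end{equation}
We regard $f_k(\Gamma)$, $k\geq0$, as a homogeneous distribution in $x-y$
supported in the forward cone. It is carried by the surface of the cone for
$k<p$, and $\Box f_0=C\delta_y$ with $C\neq0$.

Each step \eqref{2.3} multiplies the leading term of a wave with direction
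$\theta$ by $(\ell,\theta)$. The pairing of a wave at $x$ with an adjoint wave
at $y$ should then begin with $(\ell_x,\theta)^c(\ell_y,\theta)^{-c}$. For
$\theta=x-y$ null, this is $h^c$. The complete answer is as follows, with
$(c)_k=c(c+1)\cdots(c+k-1)$.

\begin{Theorem}\label{th3.1}
Near $y$, the retarded fundamental solution of $L_c$ is $E/C$, where
\begin{equation}\label{3.2}
E=h^c\sum_{k\geq0}\frac{(c)_k(-c)_k}{k!}\,\kappa^kf_k(\Gamma).
\end{equation}
If $c$ is an integer and $|c|\leq p-1$, then $L_c$ is a Huygens operator for
every smooth curve $\gamma$, and the sum stops at $k=|c|$. For all other $c$ it
is not a Huygens operator, unless $\gamma$ is a null straight line.
\end{Theorem}

\begin{proof}
Fix $y$. Then $a$ and $e$ are functions of $\tau_x$ only, and a prime will
denote the derivative in this variable. Since $\ell_x^2=\ell_y^2=0$,
\begin{gather*}
N\Gamma=\Gamma-a,\qquad Nb=b-e,\qquad(\nabla\Gamma,\nabla b)=2(\Gamma+b),\\
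T\Gamma=2+a'/\rho,\qquad Tb=2+e'/\rho.
\end{gather*}
We work at first where $\tau_x\neq\tau_y$, reading $a^c$ and $b^{-c}$ as powers
of the absolute values. Let $M=b^mf_k(\Gamma)$ with $m=-c-k$. From \eqref{3.1}
we obtain
\begin{align*}
\Box M&=-4c\,(mb^{m-1}f_k+b^mf_{k-1}),\\
L_cM&=\frac{2c}{\rho}\,(me'b^{m-1}f_k+a'b^mf_{k-1}),\\
(N+p+c)M&=-meb^{m-1}f_k-ab^mf_{k-1}.
\end{align*}
For a function $g(\tau_x)$, formula \eqref{2.1} gives
\begin{equation*}
L_c(gM)=g\,L_cM+\frac{2g'}{\rho}\,(N+p+c)M.
\end{equation*}
The choice $g=a^{c-k}e^k$ leads to
\begin{equation}\label{3.3}
L_c(h^c\kappa^kf_k)=\frac{2(ae'-a'e)}{\rho\,ab}\,h^c
\Big[(k^2-c^2)\kappa^kf_k-k\kappa^{k-1}f_{k-1}\Big].
\end{equation}
All coefficients here are smooth. The set $\tau_x=\tau_y$ is nowhere dense in
$\R^d$ and in the cone $\Gamma=0$, so \eqref{3.3} holds for all $x\neq y$.

The series \eqref{3.2} converges for $|\kappa\Gamma|<1$. Its coefficients
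$C_k=(c)_k(-c)_k/k!$ satisfy $(k^2-c^2)C_k=(k+1)C_{k+1}$. By \eqref{3.3} the
series for $L_cE$ telescopes, and $L_cE$ is supported at $y$. As $\ep\to0$ we
have $\ep^{2p}E(y+\ep x)\to f_0(x^2)$, and so
$\ep^d(L_cE)(y+\ep x)\to C\delta_0$. Thus $L_cE=C\delta_y$.

If $c$ is an integer with $|c|\leq p-1$, then $C_k=0$ for $k>|c|$, and $E$ is
carried by the light cone. Otherwise $C_p\neq0$, and inside the cone
$E=h^c\kappa^p(C_p+O(\Gamma))$. This vanishes identically only if all short
chords of $\gamma$ are null, that is, if $\gamma$ is a null line.
\end{proof}

For $p=2$, $c=1$ and a charge at rest, \eqref{3.2} reduces to \eqref{1.3}.
Together with Proposition~\ref{pr2.1}, the theorem gives in every even dimension
$d\geq6$ non-self-adjoint Huygens operators that depend on arbitrary functions
and have no continuous symmetry. One may also take $\gamma$ to be a null line for
$\tau\leq0$ and timelike for $\tau>0$. The resulting Huygens operator is
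equivalent to $\Box$ where $\tau<0$, and nowhere else.

\section{Wave functions of a Huygens operator}

From now on $p\geq2$ and $L$ is a Huygens operator \eqref{1.1} with real
analytic coefficients. Hadamard's coefficients $U_k(x,y)$ are the regular
solutions of
\begin{equation}\label{4.1}
\big((x-y,\nabla+A)+k\big)U_k=LU_{k-1},\qquad U_{-1}=0,\quad U_0(y,y)=1.
\end{equation}
Huygens' principle is equivalent to $U_p(x,y)=0$ for $(x-y)^2=0$, see
\cite{H,G}.

Choose coordinates $x=(u,v,s)$, $s\in\R^{2p}$, with $x^2=2uv+|s|^2$. We
parametrize the null directions by
\begin{equation}\label{4.2}
\theta=\theta(\xi)=(1,-|\xi|^2/2,\xi),\qquad\xi\in\R^{2p},
\end{equation}
and put $D=(\theta,\nabla)$, $\pd_i=\pd/\pd\xi_i$. Functions of $(x,\xi)$
annihilated by $D$ are called first integrals. The functions $\xi$, $s-u\xi$ and
$v+u|\xi|^2/2$ are first integrals, and together with $u$ they form a
coordinate system in which $D=\pd/\pd u$.

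Let $\cM$ be the field of germs of real meromorphic functions of $(x,\xi)$ at
a point, and let $\cC\subset\cM$ be the subfield of first integrals. Let $\cF$ be
the field generated over $\R(x)$ by the components of $A$ and their derivatives.
Denote by $\cK$ the subfield of $\cF$ consisting of algebraic functions. Then
$\cF\otimes_{\cK}\cF$ is a domain, and we write $\widetilde\cF$ for its field of
fractions. An element of $\cF(\xi)$ has two images in $\widetilde\cF(\xi)$,
which we mark by $(1)$ and $(2)$. They coincide exactly when the element lies in
$\cK(\xi)$.

For a closed form $\omega=dg$ in the variables $\xi$ set
\begin{equation*}
\cP(\omega)=e^{-g}\Delta_\xi^p\,e^{g}.
\end{equation*}
This is a polynomial in the derivatives of $g$. Each of its terms contains $2p$
differentiations, contracted in $p$ pairs. The only term with $2p$ factors is
$(dg,dg)^p$, and all others have fewer.

The goal of this section is the following statement.

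\begin{Proposition}\label{pr4.1}
There are $\beta_1,\dots,\beta_{2p}\in\cF(\xi)$ with
$D^2\beta_i=F(\pd_i\theta,\theta)$ such that the form
$\omega=\sum_i(\beta_i^{(1)}-\beta_i^{(2)})\,d\xi_i$ is closed and satisfies
$\cP(\omega)=\cP(-\omega)=0$.
\end{Proposition}

Its proof rests on two lemmas. The first pairs a wave function with an adjoint
one, as in \cite{GI}. A formula of this type for the line appears in \cite{I1}.

\begin{Lemma}\label{le4.2}
There is an analytic $\chi\in\cM$ with $D\chi=-(A,\theta)$ such that $\cP$
vanishes in $\cM\otimes_{\cC(u)}\cM$ when each $\pd^\alpha g$ is replaced by
$\pd^\alpha\chi\otimes1-1\otimes\pd^\alpha\chi$.
\end{Lemma}

\begin{proof}
For the moment let $\theta$ range over an open cone in $\R^d$ around a null
vector. Integrating from a hyperplane $u={\rm const}$, we construct a series
$Y=\sum t^jY_j(x,\theta)$ with $Y_0=e^\chi$, where $Y_j$ is homogeneous of degree
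$-j$ in $\theta$ and $(\theta,\nabla+A)Y_j=LY_{j-1}$. Let
$Y^*=\sum t^jY^*_j(y,\theta)$ be any series with the same homogeneity, and put
\begin{equation}\label{4.3}
Q=\Big[e^{-t\Box_\theta}\big(Y(x,\theta)\,Y^*(y,\theta)\big)\Big]_{\theta=x-y}.
\end{equation}
The coefficients of $Q$ satisfy the recursion in \eqref{4.1}. Indeed, the
recursion is expressed by the operator
\begin{equation*}
t\pd_t+(\theta,\nabla+\pd_\theta+A)-tL(x,\nabla+\pd_\theta).
\end{equation*}
Conjugation by $e^{t\Box_\theta}$ sends $\theta$ to $\theta+2t\pd_\theta$ and
$t\pd_t$ to $t\pd_t-t\Box_\theta$. It turns this operator into
$t\pd_t+(\theta,\pd_\theta)+(\theta,\nabla+A)-tL$, which annihilates $YY^*$.

The $k$-th equation in \eqref{4.1} determines its solution up to $Y_0(x,x-y)$
times a function of $(y,x-y)$ that is homogeneous of degree $-k$ in $x-y$.
Starting with $Y_0^*=e^{-\chi}$, we can thus choose the $Y_k^*$ one at a time so
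that $Q=\sum t^kU_k$.

Now let $x-y=r\theta(\xi)$, so that $r=u(x)-u(y)$. By homogeneity
$U_p=\sum_{l=0}^pr^{-p-l}T_l$. Each $T_l$ is a finite sum of products of a
function of $(x,\xi)$ and a function of $(y,\xi)$, and
\begin{equation*}
T_p=\frac{(-1)^p}{p!}\,\Box_\theta^p\,e^{\chi(x,\theta)-\chi(y,\theta)}.
\end{equation*}
If $H$ is homogeneous of degree $-2$ on $\R^{2p+2}$, then
$\Box_\theta^p(\theta^2H)=\theta^2\Box_\theta^pH$, cf.\ \cite{GJMS}. So for a
function $G$ of degree zero, $\Box_\theta^pG$ on the null cone depends only on the
restriction of $G$ to the cone. Using an extension independent of $\theta_v$ we get
\begin{equation}\label{4.4}
(\Box_\theta^pG)(\theta(\xi))=\Delta_\xi^p\,G(\theta(\xi)).
\end{equation}

Elements of $\cM$ that are linearly independent over $\cC$ have a nonzero
Wronskian with respect to $D$. Therefore $\cM\otimes_\cC\cM$ embeds into the
functions of a null line and two points on it. In this ring the condition $U_p=0$
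reads $\sum_l(u\otimes1-1\otimes u)^{p-l}T_l=0$. In the quotient
$\cM\otimes_{\cC(u)}\cM$ it becomes $T_p=0$, which is our claim.
\end{proof}

The second lemma propagates algebraicity along chains of curves, in the manner of
\cite{BER}. Let $\overline\cF$ and $\overline\cK$ be the algebraic closures. Any
finitely many elements of $\overline\cF$ can be realized as holomorphic functions
on a small ball in $\C^d$. Let $Z$ be either the whole $(x,\xi)$-space or a
hypersurface $\varphi=0$, where $\varphi\in\overline\cF[\xi]$ is irreducible and
divides $D\varphi$. Denote by $\overline\cF(Z)$ the field of functions induced on
$Z$ by $\overline\cF(\xi)$.

\begin{Lemma}\label{le4.3}
At least one of the following holds.
\begin{enumerate}
\item[(a)] $Z$ is algebraic, and so is every first integral in $\overline\cF(Z)$.
\item[(b)] $Z$ is a hypersurface, $\varphi=(\nu,\theta)$ with
$\nu\in\overline\cF^{\,d}$, and the hyperplanes $\nu^\perp$ are tangent to a
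foliation of the $x$-space.
\end{enumerate}
\end{Lemma}

\begin{proof}
Near a generic point of $Z$ take as coordinates $x$ and $\xi'$, where $\xi'$
consists of all, or all but one, of the $\xi_i$. Consider the Lie algebra
generated by $D$ and the fields $\pd/\pd\xi'_i$.

Suppose that it does not span the tangent space. Then it spans the preimage of a
proper integrable distribution on the $x$-space, and this distribution contains
$\theta(\xi)$ for $(x,\xi)\in Z$. So $Z$ is a hypersurface, and $\varphi$ divides
$(\nu,\theta)$ for each $\nu$ normal to the distribution. As $2p\geq4$, a
nonconstant polynomial $(\nu,\theta(\xi))$ is irreducible. This gives (b).

Suppose now that it spans the tangent space. Let $\cA\subset\overline\cF(Z)$ be
the field generated by $u$ and the first integrals. It contains $x$ and $\xi$.
We may also use as coordinates on $Z$ the function $u$ and some of the first
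integrals listed after \eqref{4.2}. The corresponding partial derivatives commute
with $D$, so they preserve $\cA$. The fields $\pd/\pd\xi'_i$ are combinations of
them with coefficients in $\cA$, and preserve $\cA$ as well.

We claim that if $g\in\cA$ and $X$ is one of $D$, $\pd/\pd\xi_i'$, then
$g\circ\exp(\ep X)$ is algebraic over $\cA(\ep)$. This is clear for $D$. For the
other fields it is algebraic over $\overline\cF(Z)(\ep)$, because $g$ is algebraic
over $\overline\cF(\xi')$. The coefficients of an algebraic relation solve a
linear system formed from the Taylor coefficients in $\ep$. These lie in $\cA$, so
a relation exists over $\cA$.

Let $n=\dim Z$. By the Chow--Rashevskii theorem, there are $X_1,\dots,X_n$ among
our fields for which $\exp(\ep_1X_1)\circ\dots\circ\exp(\ep_nX_n)(z)$ has a
generically nonzero Jacobian in $\ep$. By the claim and induction, the pull-back
of $g\in\cA$ under this map is algebraic over $\cA(\ep_1,\dots,\ep_n)$. For
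generic fixed $z$ it is an algebraic function of $\ep$. Hence any $n+1$ elements
of $\cA$ are algebraically dependent over $\C$, and (a) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr4.1}]
The commutator $[\pd_i,D]=(\pd_i\theta,\nabla)$ commutes with $D$. It follows that
\begin{equation}\label{4.5}
D^2\pd_i\chi=F(\pd_i\theta,\theta),
\end{equation}
and that $D^{|\alpha|+1}\pd^\alpha\chi$ is a polynomial in $\xi$ and the
derivatives of $A$. Let $\cE\subset\cM$ be the field generated by $\cC$ and
$\cF(\xi)$. Cauchy's formula for repeated integration gives, for
$1\leq|\alpha|\leq2p$,
\begin{equation*}
\pd^\alpha\chi=k_\alpha+\sum_jq_{\alpha j}I_j,\qquad k_\alpha\in\cE,\quad
q_{\alpha j}\in\cC[u],\quad DI_j\in\cE.
\end{equation*}
We may take the $I_j$ to be linearly independent over $\cC$ modulo $\cE$.
Ostrowski's theorem says that such primitives are algebraically independent over
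$\cE$, see \cite{K}. In Lemma~\ref{le4.2} we can therefore send $I_j$ to an
indeterminate $\ep_j$ in the first factor and to zero in the second. The part of
degree $2p$ in $\ep$ of the resulting identity is
\begin{equation*}
\Big(\sum_{|\alpha|=1}\Big(\sum_jq_{\alpha j}\ep_j\Big)^2\Big)^p=0.
\end{equation*}
The $q_{\alpha j}$ are real, so they vanish for $|\alpha|=1$. Thus
$\pd_i\chi\in\cE$.

Put $\cC_0=\cC\cap\cF(\xi)$. The Wronskian criterion shows that $\cC$ and
$\cF(\xi)$ are linearly disjoint over $\cC_0$, so $\cE$ is the field of fractions
of $\cR=\cC\otimes_{\cC_0}\cF(\xi)$. By \eqref{4.5}, the elements of $\cR$ that
multiply both $\pd_i\chi$ and $D\pd_i\chi$ into $\cR$ form a nonzero $D$-stable
ideal. Take in it a nonzero element $\sum c_j\otimes g_j$ of minimal length, with
$g_1=1$. Its derivative is shorter, hence zero. The element thus lies in the field
$\cC$, and $\pd_i\chi\in\cR$. Applying a $\cC_0$-linear projection $\cC\to\cC_0$ we
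obtain $\beta_i\in\cF(\xi)$ with $D^2\beta_i=F(\pd_i\theta,\theta)$.

The difference $\pd_i\chi-\beta_i$ belongs to $\cC[u]$. This ring consists of the
elements annihilated by a power of $D$, so it is stable under the $\pd_j$. Hence
$\pd_i\beta_j-\pd_j\beta_i\in\cC_0[u]$, and in Lemma~\ref{le4.2} we may replace
$\pd^\alpha\pd_i\chi$ by $\pd^\alpha\beta_i$. By linear disjointness the identity
then holds in $\cF(\xi)\otimes_{\cC_0(u)}\cF(\xi)$. Lemma~\ref{le4.3}, applied to the
whole space, gives $\cC_0\subset\cK(\xi)$. So this ring maps to
$\widetilde\cF(\xi)$, the form $\omega$ is closed, and $\cP(\omega)=0$. Exchanging
the two factors gives $\cP(-\omega)=0$.
\end{proof}

\section{Certain rational forms on the sphere of light rays}

The complex null directions form a quadric $\mathcal Q$ of dimension $2p$. Every
choice of coordinates $(u,v,s)$, real or complex, provides a chart \eqref{4.2} on
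it. By \eqref{4.4}, the equation $\cP(\omega)=0$ does not depend on the chart.

\begin{Proposition}\label{pr5.1}
Let $\omega\neq0$ be a real closed rational one-form on $\mathcal Q$, all of whose
poles are hyperplane sections. If $\cP(\omega)=\cP(-\omega)=0$, then
\begin{equation*}
\omega=c\,d\log\frac{(\nu_1,\theta)}{(\nu_2,\theta)},
\end{equation*}
where $\nu_1,\nu_2$ are real null vectors and $c\in\{1,\dots,p-1\}$. The same is true
over any real closed field.
\end{Proposition}

\begin{proof}
Once the degrees are fixed the assertion is of first order, so by Tarski's
principle it suffices to work over $\R$. Let $\varphi_i=(\nu_i,\theta)$ define the
poles. Since $\mathcal Q$ is simply connected, $\omega=dg$ with
\begin{equation*}
g=R+\sum_ic_i\log\varphi_i,\qquad\sum_ic_i=0,
\end{equation*}
where $R$ is a real rational function.

{\em Each $\nu_i$ is null.} Otherwise $(d\varphi_i,d\varphi_i)\neq0$ on
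$\varphi_i=0$. If $R$ has a pole of order $n\geq1$ there, a term of $\cP(\omega)$
with $m$ factors has a pole of order at most $mn+2p$. The term $(dg,dg)^p$ attains
this bound and cannot cancel. If $R$ is regular there, the leading term of
$\cP(\pm\omega)$ shows that both $c_i$ and $-c_i$ lie in $\{0,\dots,2p-1\}$. Then
$\omega$ has no pole at $\varphi_i$.

{\em The function $R$ is constant.} Suppose that it has a pole of order $n\geq1$
along $\varphi=(\nu,\theta)$, and let $H$ be the restriction of $R\varphi^n$ to
$\varphi=0$. Choose a chart $\xi=(z,\tilde z,\xi')$ with $\varphi=z$ and
$\Delta_\xi=2\pd_z\pd_{\tilde z}+\Delta_{\xi'}$. A contraction now raises the order
of the pole by at most one, so a term with $m$ factors has order at most $mn+p$. The
coefficient of $z^{-2pn-p}$ in $\cP(\omega)$ is $(-2nH\pd_{\tilde z}H)^p$. Hence
$\pd_{\tilde z}H=0$. In other words, $H$, which is homogeneous of degree $n$ in
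$\theta$, is invariant under $\theta\mapsto\theta+\ep\nu$.

If $\nu$ is real, take a real chart with $\nu=\theta(0)$. Then
$\varphi=-|\xi|^2/2$, and $H$ is homogeneous of degree $n$ in $\xi$. Expand $R$ in
homogeneous components at $\xi=0$. The lowest component of any other $\varphi_j$
is constant or linear, so it is prime to $\varphi$. It follows that the component of
$R$ of degree $-n$ is not zero.

If $\nu$ is not real, its real and imaginary parts span a spacelike plane. Take a
real chart in which $\varphi$ is proportional to $\xi_1+i\xi_2$, and expand $R$ in
homogeneous components with respect to $(\xi_1,\xi_2)$. Only $\varphi$ and
$\overline\varphi$, among the $\varphi_j$, vanish on $\xi_1=\xi_2=0$, because the
span of $\nu,\overline\nu$ has just two null directions. As $H$ is independent of
$\xi_1-i\xi_2$, the component of degree $-n$ is again not zero.

In both cases the lowest component $R_0$ of $R$ is real and has negative degree.
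The lowest component of $\cP(\omega)$ is then $|\nabla R_0|^{2p}\neq0$, the gradient
being taken in the variables of the expansion. This is a contradiction.

{\em There are just two poles.} We now have $e^g={\rm const}\prod\varphi_i^{c_i}$
with all $c_i\neq0$. If $(\nu_i,\nu_j)\neq0$, choose a chart in which $\varphi_i$ and
$\varphi_j$ are proportional to $z$ and $\tilde z$. No other factor vanishes
identically on $z=\tilde z=0$. The lowest components of $\Delta_\xi^pe^{\pm g}$ in
$(z,\tilde z)$ give
\begin{equation*}
(\pd_z\pd_{\tilde z})^p\,z^{c_i}\tilde z^{c_j}=
(\pd_z\pd_{\tilde z})^p\,z^{-c_i}\tilde z^{-c_j}=0.
\end{equation*}
So $c_i$ and $c_j$ are integers of opposite signs, of absolute value at most $p-1$. A
non-real $\nu_i$ would occur together with $\overline\nu_i$, with exponent
$\overline c_i$, and $(\nu_i,\overline\nu_i)\neq0$. This is impossible. Thus all
$\nu_i$ are real. Two distinct real null directions are never orthogonal, so there
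are at most two of them, and $\sum c_i=0$ finishes the proof.
\end{proof}

\section{Huygens operators with a non-algebraic field}

We call a form algebraic if its components are algebraic functions of $x$. This
notion is conformally invariant.

\begin{Theorem}\label{th6.1}
Let $L$ be a Huygens operator \eqref{1.1} with real analytic coefficients in
dimension $d=2p+2\geq6$, and suppose that its field $F$ is not algebraic. Then, on a
smaller domain and after a real conformal transformation,
\begin{equation}\label{6.1}
F=cF_\gamma+F_0.
\end{equation}
Here $\gamma$ is a real analytic curve, $F_0$ is algebraic, and $c$ is an integer with
$1\leq|c|\leq p-1$. Every such $\gamma$ and $c$ occurs, with $F_0=0$, as the field of
a Huygens operator.
\end{Theorem}

\begin{proof}
The last statement is contained in Theorem~\ref{th3.1}. For the rest, let $\beta_i$ and
$\omega$ be as in Proposition~\ref{pr4.1}. The bivectors $\pd_i\theta\wedge\theta$ span
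a Lorentz invariant subspace of $\Lambda^2\R^d$, hence all of it. So a two-form $F$ is
algebraic as soon as $F(\pd_i\theta,\theta)\in\cK(\xi)$ for all $i$. In particular
$\omega\neq0$.

We first locate the poles of $\omega$. Let $\varphi\in\overline\cF[\xi]$ be an
irreducible factor of the denominator of some $\beta_i$. Since $D^2\beta_i$ has no
poles, $\varphi$ divides $D\varphi$, and Lemma~\ref{le4.3} applies. Suppose that (a)
holds, so that we can take $\varphi\in\overline\cK[\xi]$. In the coordinates $u,q$,
where $q$ denotes the first integrals listed after \eqref{4.2}, the hypersurface $Z$
has a local equation $q_1=\zeta(q')$. Expand each $\beta_j$ in powers of $q_1-\zeta$. The
coefficients of the negative powers lie in $\overline\cF(Z)$ and are annihilated by
$D^2$. They are linear in $u$ with first integrals as coefficients, hence algebraic.
The field $\overline\cK(Z)$ is algebraically closed in $\overline\cF(Z)$, so we can
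remove the leading term by subtracting an element of $\overline\cK(\xi)$. Repeating
this, we see that $\beta_j$ differs from an element of $\overline\cK(\xi)$ by a function
regular at $\varphi$.

Embed $\widetilde\cF$ in the field of fractions of
$\overline\cF\otimes_{\overline\cK}\overline\cF$. We have just seen that the polar parts
of type (a) cancel in $\omega$. So each pole of $\omega$ in the chart \eqref{4.2} is one of the two images of a
polynomial of type (b). The complement of the chart is a hyperplane section too.

The field $\cF$ consists of real germs, so it can be ordered. Two copies of an ordered
field can be amalgamated over an ordered subfield, and therefore $\widetilde\cF$ embeds in
a real closed field. By Proposition~\ref{pr5.1}, $\omega$ has exactly two poles, with
residues $\pm c$. They are distinguished by their residues, so they are defined over
$\widetilde\cF$. The exchange of the two copies of $\cF$ changes the sign of $\omega$ and
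interchanges the poles. Neither of them can then be the complement of the chart. Thus they
are $(\nu^{(1)},\theta)$ and $(\nu^{(2)},\theta)$, where $\nu$ is null and of type (b).
Each copy of $\cF$ is algebraically closed in $\widetilde\cF$, so we may take
$\nu\in\cF^d$. After a change of sign of $c$, if necessary, we obtain
\begin{equation}\label{6.2}
\beta_i-c\,\pd_i\log(\nu,\theta)\in\cK(\xi).
\end{equation}

Next we identify the leaves of the real foliation $\nu^\perp$. Since $(\nu,\theta)$
divides $D(\nu,\theta)$, the symmetric form $(\nabla_X\nu,X')$ on $\nu^\perp$ vanishes on
the complex null vectors. It is therefore a multiple of the metric:
$\nabla_X\nu\equiv\mu X$ modulo $\nu$, for $X\in\nu^\perp$. If $\mu=0$ identically, the
leaves are null hyperplanes. Otherwise shrink the domain and rescale $\nu$ so that
$\mu=1$. Along a leaf we then have $d(x-\nu)=\nu\vartheta$ for some one-form $\vartheta$.
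Differentiating gives $dx\wedge\vartheta\equiv0$ modulo $\nu$. As $dx$ has rank $2p$ modulo
$\nu$, this forces $\vartheta=0$. So $x-\nu=\gamma(\tau)$ depends only on the leaf, and
$\nu$ is the vector $\ell$ of section 2.

In this case \eqref{2.1} gives $D\log(\ell,\theta)=-(\gamma',\theta)/\rho$. As in
\eqref{4.5}, we conclude that
$D^2\pd_i\log(\ell,\theta)=F_\gamma(\pd_i\theta,\theta)$. Applying $D^2$ to \eqref{6.2}
shows that $F-cF_\gamma$ is algebraic.

If the leaves are hyperplanes $(\nu(\tau),x)=\sigma(\tau)$, then
$D\log(\nu,\theta)=-(B,\theta)$ with $B=\nu'/((\nu',x)-\sigma')$, and in the same way
$F-c\,dB$ is algebraic. A generic inversion turns these hyperplanes into the light cones of
a curve $\gamma$. It changes $\log(\nu,\theta)$ by a function of $x$ and a first integral,
so it takes $dB$ to $F_\gamma$.
\end{proof}

We end by following the proof for the operators of section 2.

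\begin{Example}\label{ex6.2}
Let $L=L_c$, with $c\neq0$ real and $\gamma$ a timelike analytic curve that is not
algebraic. Write $\ell$ as a multiple of $\theta(\eta(x))$. Then $(\ell,\theta)$ is a
multiple of $|\xi-\eta|^2$, and up to a first integral and a function of $x$,
\begin{equation*}
\chi=c\log|\xi-\eta(x)|^2,\qquad\text{so that}\qquad
\beta_i=2c\,\frac{\xi_i-\eta_i}{|\xi-\eta|^2}.
\end{equation*}
The only pole is of type (b) in Lemma~\ref{le4.3}, the leaves being the cones
$\tau={\rm const}$. The form of Proposition~\ref{pr4.1} is $\omega=dg$ with
\begin{equation*}
e^g=\frac{|\xi-\eta^{(1)}|^{2c}}{|\xi-\eta^{(2)}|^{2c}}.
\end{equation*}
In a chart that has $\eta^{(1)}$ at the origin and $\eta^{(2)}$ at infinity this is a
multiple of $|\xi|^{2c}$, and
\begin{equation*}
\Delta_\xi^p|\xi|^{2c}=(-4)^p\,(c)_p(-c)_p\,|\xi|^{2c-2p}.
\end{equation*}
The factor $(c)_p(-c)_p$ is the one that multiplies the first term of \eqref{3.2} not
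carried by the light cone. So the necessary condition of Proposition~\ref{pr4.1} is in this
case sufficient as well. For $d=6$ it leaves $c=\pm1$, and $c=1$ gives the moving version
of \eqref{1.2}.
\end{Example}

We know no real Huygens operator \eqref{1.1} whose field is not, up to a conformal map, of
the form $cF_\gamma$. It would be interesting to decide whether $F_0$ always vanishes in
\eqref{6.1}, and whether the algebraic fields are of this form too. The comparison of two
copies of $\cF$ used above gives no information about them.

\end{document}
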